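\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\avg}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Two-point Function, Plateau and Torus Scaling Limit of\\ Critical Long-ranged $|\varphi|^4$ and $O(n)$ Models at Every Coupling}
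\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $n$-component $|\varphi|^4$ model with interaction $(-\Delta)^{\alpha/2}$, $0<\alpha<2$, at its critical point. The number of components $n\ge2$ and the coupling $g\in(0,\infty]$ are arbitrary, so the classical Heisenberg and spin $O(n)$ models are included. We assume $d>\max\{3\alpha,5\alpha-2\}$, which allows every $\alpha$ when $d\ge8$ and every $\alpha<1$ when $d\ge3$. We obtain the exact decay of the two-point function, the exact height of its plateau on the torus, a quartic limit law for the total spin, a fractional Gaussian limit for the other modes, and the critical isotherm. The proof needs neither a small parameter nor the second Griffiths inequality for vector spins. It follows the cumulants along a cut-off flow and controls them by the recent Lee--Yang theorem for $O(n)$ ferromagnets.
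\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix integers $d\ge1$ and $n\ge2$, and let $\Lambda=(\Z/L\Z)^d$ be the torus of volume $V=L^d$. For $f,f':\Lambda\to\C^n$ we use the bilinear pairing $(f,f')=\sum_xf_x\cdot f'_x$. The components of a field are written $f=(f^1,\dots,f^n)=(f^1,f^\perp)$.

\begin{definition}\label{def:model}
Let $\alpha\in(0,2)$, $\nu\in\R$ and $g\in(0,\infty)$. The long-ranged $|\varphi|^4$ model is the probability measure on $(\R^n)^\Lambda$ with density proportional to $e^{-H}$, where
\begin{align}
H(\varphi)=\frac12\big(\varphi,(-\Delta)^{\alpha/2}\varphi\big)+\sum_{x\in\Lambda}\Big(\frac\nu2|\varphi_x|^2+\frac g4|\varphi_x|^4\Big).
\end{align}
For $g=\infty$, we drop the sum and replace Lebesgue measure by the uniform measure on the sphere $|\varphi_x|^2=e^{-\nu}$. This is the spin $O(n)$ model at inverse temperature $e^{-\nu}$.
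\end{definition}

The interaction is ferromagnetic and decays like $|x|^{-d-\alpha}$. In the notation of \cite{P25a}, $\alpha=2-\eta$. The two-point function, the susceptibility and the critical point are
\begin{align}
G^L(x)=\avg{\varphi^1_0\varphi^1_x},\qquad \chi^L(\nu)=\sum_xG^L(x),\qquad \nu_c=\sup\Big\{\nu:\sup_L\chi^L(\nu)=\infty\Big\}.
\end{align}
A high-temperature bound gives $\nu_c<\infty$, and the infrared bound \cite{FILS78} gives $\nu_c>-\infty$ when $d>\alpha$.

For one or two components, correlation inequalities give access to the critical point at every coupling \cite{A82,F82,AF88}. These arguments rest on the second Griffiths inequality, which is not available for $n\ge3$. The known critical asymptotics for $n\ge3$ on Euclidean lattices rely on a small parameter.

\subsection{Addressed problems}

Park \cite{P25a} constructs a renormalisation group map for small $g$ and poses three problems for general $n$: the decay of the critical two-point function, its plateau on the torus, and the scaling limit on the torus. They are solved in \cite{P25b} for small $g$, $d\ge4$ and $\alpha\in(3/2,2]$. The introduction of \cite{P25a} singles out models that are not weakly coupled as a main gap. We solve the three problems at every coupling, in the range \eqref{eq:range}.

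Let $Y$ be an $\R^n$-valued random variable with density proportional to $e^{-|y|^4/4}$, and let $\cG=(-\Delta)^{-\alpha/2}$ be the Green function on $\Z^d$. Then
\begin{align}
\E|Y|^2=\frac{2\Gamma(\frac{n+2}4)}{\Gamma(\frac n4)},\qquad \cG(x)\sim\frac{\Gamma(\frac{d-\alpha}2)}{2^\alpha\pi^{d/2}\Gamma(\frac\alpha2)}\,|x|_2^{\alpha-d}.
\end{align}

\begin{theorem}\label{thm:main}
Let $n\ge2$, $g\in(0,\infty]$, $\alpha\in(0,2)$ and
\begin{align}\label{eq:range}
d>\max\{3\alpha,\;5\alpha-2\}.
\end{align}
There is $g_*\in(0,\infty)$ such that the following hold at $\nu=\nu_c$.
\begin{enumerate}
\item[(i)] \emph{(Two-point function)} The limit $G^{\Z^d}(x)=\lim_{L\to\infty}G^L(x)$ exists, and $G^{\Z^d}(x)\sim\cG(x)$ as $|x|\to\infty$.
\item[(ii)] \emph{(Plateau)} As $|x|\to\infty$, uniformly in $L\ge2|x|_\infty$,
\begin{align}
G^L(x)=\Big(G^{\Z^d}(x)+\frac{\E|Y|^2}{n\sqrt{g_*}}\,L^{-d/2}\Big)(1+o(1)).
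\end{align}
\item[(iii)] \emph{(Scaling limit)} Let $f\in C^\infty(\R^d/\Z^d;\R^n)$ have mean zero, and let $f_L$ be the function $L^{-(d+\alpha)/2}f(\cdot/L)$ minus its average over $\Lambda$. Let $\Phi=V^{-1}\sum_x\varphi_x$. As $L\to\infty$,
\begin{align}
\big((g_*V)^{1/4}\Phi,\;(f_L,\varphi)\big)\longrightarrow(Y,N_f)\quad\text{in distribution},
\end{align}
where $N_f$ is a centred Gaussian of variance $(f,(-\Delta)^{-\alpha/2}f)$, independent of $Y$.
\item[(iv)] \emph{(Critical isotherm)} If $M^L(h)$ is the mean of $\varphi^1_0$ for the Hamiltonian $H-h\sum_x\varphi_x^1$, then
\begin{align}
\lim_{h\downarrow0}\limsup_{L\to\infty}\big|(g_*/h)^{1/3}M^L(h)-1\big|=0 .
\end{align}
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(i)] Condition \eqref{eq:range} holds for all $\alpha\in(0,2)$ when $d\ge8$. It also covers the three-dimensional Heisenberg ferromagnet with $\alpha<1$.
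\item[(ii)] The only non-universal constant is $g_*$, and part (iv) identifies it in infinite volume. The plateau exponent $d/2$ does not depend on $\alpha$, as predicted in \cite{LB97}.
\item[(iii)] The theorem is expected to hold for all $d>2\alpha$. We do not reach $2\alpha<d\le\max\{3\alpha,5\alpha-2\}$, the critical dimension, or the nearest-neighbour model. We also make no claim about $\nu<\nu_c$, or about the rate at which the susceptibility diverges as $\nu\downarrow\nu_c$.
\end{enumerate}
\end{remark}

\subsection{Cut-off flow}

Let $w(r)=c_\alpha r^{-1-\alpha}$, normalised so that $\int_0^\infty(1-e^{-r^2t})w(r)\,dr=t^{\alpha/2}$. Put
\begin{align}
P_r=e^{r^2\Delta},\qquad K_{s,r}=\int_s^rP_t\,w(t)\,dt,\qquad \tau_r=\int_r^\infty w(t)\,dt\asymp r^{-\alpha}.
\end{align}
The \emph{model with cut-off} $r\ge1$ has Hamiltonian $H+\frac12(\varphi,K_{r,\infty}\varphi)$ and expectation $\avg{\cdot}_r$. It is a ferromagnet with couplings $J_r(x)=\int_0^rP_t(x)w(t)\,dt$ for $x\ne0$, and we set $J_r(0)=0$. Both $\sum_xJ_r(x)$ and the diagonal part of the interaction are bounded uniformly in $r$ and $L$.

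Let $Z_r(h)=\avg{e^{(h,\varphi)}}_r$ and $W_r=\log Z_r$. Differentiating in $r$ gives the Polchinski equation \cite{Pol84,BK87}
\begin{align}\label{eq:flow}
\partial_rW_r=\frac{w(r)}2\sum_{x,y}P_r(x-y)\big(\nabla_x\cdot\nabla_yW_r+\nabla_xW_r\cdot\nabla_yW_r\big)+\text{const},
\end{align}
where $\nabla_x$ is the gradient in $h_x$ and the constant keeps $W_r(0)=0$. We write $G_r$ and $\chi_r$ for the two-point function and the susceptibility of $\avg\cdot_r$, and
\begin{align}
\mu_r=\chi_r^{-1}-\tau_r .
\end{align}
For a Gaussian field, $\mu_r$ would be constant in $r$ and would vanish at the critical point.

\subsection{Overview of the proof}

In Section~\ref{sec:LY}, the Lee--Yang theorem is used to bound cumulants with arbitrary bounded test functions by cumulants of the total spin. This makes the first term in \eqref{eq:flow} tractable. The same theorem gives a Simon inequality, and shows that decay of the two-point function forces decay of all cumulants.

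Section~\ref{sec:zeros} contains the input that replaces a small parameter: at most $CV\chi^3h^3$ Lee--Yang zeros lie within distance $h$ of the origin. When $\chi_r=O(r^\alpha)$, the error in the flow is then governed by $r^{3\alpha-d}$, which is small at large scales when $d>3\alpha$.

Section~\ref{sec:I} assumes $\chi_r\le2/\tau_r$ and shows that the correlation length is at most $r^{1+o(1)}$. This is the only place where $d>5\alpha-2$ is needed. Section~\ref{sec:II} compares different tori and verifies the assumption at $\nu_c$ by continuity in $\nu$. Section~\ref{sec:III} proves that the quartic coupling converges. Once $r\gg L$, the remaining interaction is of Curie--Weiss type, and Section~\ref{sec:proof} treats it by an integral over $\R^n$.

\subsection{Relation to earlier works}

Parts (i) and (iv) were predicted in \cite{FMN72}, and the quartic law in \cite{BZ85}. The closest rigorous result is \cite{P25b}, whose statements we follow in (i)--(iii). The weakly coupled hierarchical model is treated in \cite{MPS23}. For $n=1$, part (i) is known for spread-out interactions \cite{CS15}, and a near-critical lower bound for the short-range plateau is proved in \cite{LPS25}.

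The Lee--Yang theorem for all $n$ is due to Liu \cite{L26} and Sun \cite{S26}. Reading off cumulant bounds from the zeros goes back to Newman \cite{N75}, and such bounds were used along a hierarchical flow in \cite{HHW01}. The idea of analysing a long-range model non-perturbatively by raising an interaction cut-off is taken from Hutchcroft's work on percolation \cite{H25}. Lemma~\ref{lem:simon} uses the local Ward identity of Aizenman and Simon \cite{AS80}, who obtained a Simon inequality for $n\le4$. Proposition~\ref{prop:cubic} adapts Fr\"ohlich's proof of the tree bound \cite{F82} to one component conditioned on the others.

\subsection{Notation and choice of parameters}\label{sec:notation}

The standard basis of $\R^n$ is $e_1,\dots,e_n$, and $\one$ is the constant field $e_1$. We write $|x|$ for the $\ell^\infty$ distance from $x$ to the origin, and $B_\ell=\{x:|x|\le\ell\}$. Fourier transforms are $\hat G(p)=\sum_xG(x)e^{ip\cdot x}$. A superscript $L$ indicates the torus when needed. Cumulants in a field $b$ are denoted by
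\begin{align}
u_k^b(v_1,\dots,v_k)=D^kW(b)[v_1,\dots,v_k],\qquad u^b_k(v)=u^b_k(v,\dots,v),\qquad u_k=u_k^0 .
\end{align}
They are complex multilinear, and the label $r$ is omitted. The parameters are as follows.

\begin{itemize}
\item Choose $\nu_+$ so that $\chi_r\le1$ for all $r$, $L$ and $\nu\ge\nu_+-1$. This is possible by the Brascamp--Lieb inequality if $g<\infty$, and by a high-temperature expansion if $g=\infty$. Let
\begin{align}
\nu_*=\inf\Big\{\nu:\sup_L\sup_{\nu'\ge\nu}\chi^L(\nu')<\infty\Big\}\in[\nu_c,\nu_+).
\end{align}
We always take $\nu\in[\nu_*-1,\nu_+]$. Proposition~\ref{prop:critical} shows that $\nu_*=\nu_c$.
\item For $\delta\in(0,1)$, put $d'=d/(1+\delta)$ and $\gamma=(d'-3\alpha)/2$. By \eqref{eq:range}, we can fix $\delta$ so small that
\begin{align}\label{eq:delta}
\begin{aligned}
\gamma&>\max\{0,\alpha-1\}, &\qquad (1-\delta)(\alpha+\gamma/2)&>(1+\delta)\alpha,\\
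d'&>\alpha+\tfrac23d(1+\delta), & (1-\delta)(d'-\alpha)&>d/2 .
\end{aligned}
\end{align}
\item The flow is stopped at $R=L^{1+\delta}$. Note that $R^\alpha\le V^{1/3}$. For $1\le r\le R$,
\begin{align}\label{eq:pi}
\pi_r:=P_r(0)=\frac1V\sum_p\hat P_r(p)\le C(r^{-d}+V^{-1})\le Cr^{-d'} .
\end{align}
\item Constants $c,C,C_k>0$ may depend on $d,\alpha,n,g$ and on auxiliary exponents, but not on $\nu,r,L$. We write $O(r^{-\infty})$ for a quantity that is $O(r^{-N})$ for every $N$.
\end{itemize}

\section{Consequences of the Lee--Yang theorem}\label{sec:LY}

In this section and the next, $r$ is fixed and dropped from the notation. We first record two elementary bounds.

\begin{lemma}\label{lem:moments}
We have $\chi\ge G(0)\ge c$. If $g<\infty$, then in a real field $h$,
\begin{align}
\max_x\avg{|\varphi_x|^{2k}}\le C_k(1+\|h\|_\infty)^{2k/3}.
\end{align}
The second bound holds on any finite set, for any quadratic interaction with bounded absolute row sums.
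\end{lemma}

\begin{proof}
The first Griffiths inequality gives $G\ge0$. Given the other spins, the law of $|\varphi_0|$ is the single-spin law tilted by an increasing function, so $G(0)\ge c$. For the second bound, let $k\ge2$, integrate by parts against $|\varphi_x|^{2k-4}\varphi_x$ at a maximising site $x$, and apply H\"older's inequality.
\end{proof}

\subsection{Cumulant bounds}

\begin{theorem}[{\cite[Theorem~1.1]{L26}, \cite[Corollary~1 and Section~3.3]{S26}}]\label{thm:LY}
For a finite ferromagnet with spins uniform on spheres in $\R^n$, the function $Z$ has no zeros in
\begin{align}
\cD=\{h:\Re h^1_x>|\Im h_x^\perp|\text{ for all }x\}.
\end{align}
It is a locally uniform limit of polynomials with no zeros in $\cD$.
\end{theorem}

A $|\varphi|^4$ spin is a limit of rescaled sums of ferromagnetically coupled spherical spins \cite{DN75}. By Hurwitz's theorem, both statements therefore hold for $g<\infty$ too.

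Let $\cM$ be the real vector space of fields $f$ with $f^1$ real and $f^\perp$ purely imaginary, and let
\begin{align}
\cC=\{f\in\cM:f^1_x\ge|f^\perp_x|\text{ for all }x\}.
\end{align}
Then $\cD=i\cM+\operatorname{int}\cC$. The space $i\cM$ contains all real fields orthogonal to $e_1$. The symmetry $\varphi^1\mapsto-\varphi^1$ shows that $Z$ is real on $i\cM$.

\begin{lemma}\label{lem:cum}
Let $b\in i\cM$ with $Z(b)\neq0$, let $f,f'\in\cC$, and let $k\ge1$.
\begin{enumerate}
\item[(i)] We have $0\le u_2^b(f',f)\le4u_2^b(f'^1e_1,f^1e_1)$ and
\begin{align}
|u^b_{k+1}(f',f,\dots,f)|\le k!\,u_2^b(f',f)\,u^b_2(f)^{(k-1)/2}.
\end{align}
\item[(ii)] For complex fields with $\|v_i\|_\infty\le1$, we have $|u^b_{2k}(v_1,\dots,v_{2k})|\le C^k|u^b_{2k}(\one)|$.
\item[(iii)] We have $\avg{(f,\varphi)^{2k}}\le(2k-1)!!\,u_2(f)^k$. If $f,f'$ are real, then $DW(hf)[f']\le h\,u_2(f',f)$ for $h\ge0$.
\end{enumerate}
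\end{lemma}

\begin{proof}
By continuity we may take $f\in\operatorname{int}\cC$. The entire function $z\mapsto Z(b+zf)$ has order at most $4/3$. It is real on the imaginary axis and has no zeros with $\Re z>0$, so all its zeros are imaginary. Hadamard's theorem gives
\begin{align}\label{eq:hadamard}
Z(b+zf)=Z(b)e^{i\theta_0z}\prod_{j\ge1}(1-i\theta_jz)e^{i\theta_jz},\qquad \theta_j\in\R,\qquad \sum_{j\ge1}\theta_j^2=u_2^b(f).
\end{align}

If a polynomial $p$ has no zeros in $\cD$ and $h\in\cD$, then the zeros of $z\mapsto p(h+zf')$ have negative real part. Hence $\Re D\log p(h)[f']\ge0$, and in the limit $\Re DW(h)[f']\ge0$. So $F(z)=DW(b+zf)[f']$ has non-negative real part for $\Re z>0$. It is imaginary on the imaginary axis, and its poles are among the zeros of \eqref{eq:hadamard}. The Nevanlinna representation gives a finite positive measure $\sigma$, supported in $\{\theta^2\le u_2^b(f)\}$, such that
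\begin{align}\label{eq:pick}
F(z)=F(0)+\int\frac{z\,\sigma(d\theta)}{1-i\theta z},\qquad u^b_{k+1}(f',f,\dots,f)=k!\,i^{k-1}\int\theta^{k-1}\sigma(d\theta).
\end{align}
This proves $u_2^b(f',f)\ge0$ and the second bound in (i). Since $\cC$ is closed under complex conjugation, $u_2^b(f',f)\le u_2^b(f'+\bar f',f+\bar f)$, which completes (i).

By \eqref{eq:pick}, the function $(-1)^{k-1}u^b_{2k}(f)$ is non-negative on $\cC$ and increases in the directions of $\cC$. Let $v\in\cM$ with $\|v\|_\infty\le1$. For $|t|\le1/2$, both $\one+tv$ and $\one-tv$ lie in $\cC$, so $|u^b_{2k}(\one+tv)|\le|u^b_{2k}(2\one)|$. The leading coefficient of this polynomial in $t$ is $u_{2k}^b(v)$, so Chebyshev's bound gives $|u^b_{2k}(v)|\le C^k|u^b_{2k}(\one)|$. Polarising, and splitting each $v_i$ along $\cM\oplus i\cM$, costs another factor $C^k$. This proves (ii).

For $b=0$, the function \eqref{eq:hadamard} is even and equals $\prod_{j\ge1,\theta_j>0}(1+\theta_j^2z^2)$. Its coefficients are at most those of $e^{u_2(f)z^2/2}$, which is the first bound in (iii). The second follows by taking real parts in \eqref{eq:pick}.
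\end{proof}

\subsection{Decay of correlations}

Let $\psi_x=(\varphi^1_x+i\varphi^2_x)/\sqrt2$ and $\bar\psi(v)=\sum_xv_x\bar\psi_x$. Both $\psi_x$ and $\bar\psi_x$ have the form $(f,\varphi)$ with $f\in\cC$. By rotation invariance, a monomial in them has mean zero unless it has equally many factors of each kind.

\begin{lemma}\label{lem:simon}
If $0\in S\subset\Lambda$ and $y\notin S$, then
\begin{align}
G(y)\le2\sum_{z\in S,\,z'\notin S}J(z-z')\big(G(z)G(y-z')+G(z')G(y-z)\big).
\end{align}
\end{lemma}

\begin{proof}
An infinitesimal rotation of the spins in $S$ gives
\begin{align}
G(y)=\sum_{z\in S,\,z'\notin S}J(z-z')\avg{\varphi_0^1\varphi_y^2(\varphi_z^1\varphi^2_{z'}-\varphi_z^2\varphi^1_{z'})}.
\end{align}
By the first Griffiths inequality, the last expectation is at most
\begin{align}
\Psi_{zz'}:=\avg{\varphi_0^1\varphi_y^2(\varphi_z^1\varphi^2_{z'}+\varphi_z^2\varphi^1_{z'})}=\avg{\psi_0\psi_y\bar\psi_z\bar\psi_{z'}}\ge0 .
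\end{align}
For real $v$, define $b\in i\cM$ by $(b,\varphi)=i\bar\psi(v)$. Then $Z(b)=1$. By Lemma~\ref{lem:cum}(i), the covariance of $\psi_0$ and $\psi_y$ in the field $b$ is non-negative, that is,
\begin{align}
\avg{\psi_0\psi_y\bar\psi(v)^2}\le2(G*v)(0)\,(G*v)(y).
\end{align}
With $s_z=G(z)$ and $t_z=G(y-z)$, the matrix $s_zt_{z'}+s_{z'}t_z-\Psi_{zz'}$ is thus positive semi-definite. Its diagonal entries are at most $2s_zt_z$. Therefore
\[
\Psi_{zz'}\le s_zt_{z'}+s_{z'}t_z+2\sqrt{s_zt_zs_{z'}t_{z'}}\le2(s_zt_{z'}+s_{z'}t_z).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:decouple}
Split $\{x_1,\dots,x_k\}$ into two non-empty sets $A,A'$, and suppose $G(x-x')\le\epsilon$ for $x\in A$, $x'\in A'$. Then the joint cumulant of $\varphi^{i_1}_{x_1},\dots,\varphi^{i_k}_{x_k}$ has modulus at most $C_k\chi^k\sqrt\epsilon$.
\end{lemma}

\begin{proof}
Let $f,f'\in\cC$ be bounded by $1$ and supported in $A,A'$ respectively. Put $b=isf+itf'$ and $U(s,t)=u_2^b(f,f')$. By Lemma~\ref{lem:cum}(iii), each $\varphi^i_x$ is sub-Gaussian with variance at most $\chi$. Hence $|Z(b)-1|\le1/2$ for complex $|s|,|t|\le2t_0$, where $t_0=c_k\chi^{-1/2}$.

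On the real square $[-t_0,t_0]^2$, Cauchy's estimate bounds $u_2^b(f)$ and $u_2^b(f')$ by $Ct_0^{-2}$. Lemma~\ref{lem:cum}(i) then gives
\begin{align}
U\ge0,\qquad |\nabla U|\le Ct_0^{-1}U,\qquad U(0,0)\le C_k\epsilon .
\end{align}
So $U\le C_k\epsilon$ on the square. Interpolating between this bound and Cauchy's estimate for the derivatives of order up to $2j$ gives $|\nabla^jU(0,0)|\le C_kt_0^{-j-1}\sqrt\epsilon$.

Take $j=k-2$. This bounds $u_k(f,\dots,f,f',\dots,f')$ whenever both $f$ and $f'$ occur. These are polynomials in $(f,f')$, bounded on a set with non-empty interior, so their coefficients obey the same bound up to a constant.
\end{proof}

\section{Density of Lee--Yang zeros}\label{sec:zeros}

By \eqref{eq:hadamard}, there are $0<\zeta_1\le\zeta_2\le\cdots$ such that
\begin{align}\label{eq:ak}
Z(z\one)=\prod_j\Big(1+\frac{z^2}{\zeta_j^2}\Big),\qquad a_k:=\frac{(-1)^{k-1}}Vu_{2k}(\one)=\frac{2(2k-1)!}V\sum_j\zeta_j^{-2k}.
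\end{align}
In particular $a_1=\chi$.

\begin{proposition}\label{prop:cubic}
For $0\le h\le1$, we have $V^{-1}W(h\one)\ge\frac12\chi h^2-C\chi^3h^3$. For all $h\ge0$, we have $V^{-1}W(h\one)\le C(h+h^{4/3})$.
\end{proposition}

\begin{proof}
First let $g<\infty$. The single-spin weight is $F(|\varphi_x|^2)$ with $F(s)=e^{-gs^2/4-\nu's/2}$, where $\nu'$ includes the diagonal part of the interaction. We condition on $\varphi^\perp$ and write $\phi=\varphi^1$. For $t\in[0,\infty)^\Lambda$ and $h\ge0$, let
\begin{align}
\cZ_h(t)=\int e^{\frac12(\phi,J\phi)+h\sum_x\phi_x}\prod_xF\big(\phi_x^2+|\varphi_x^\perp|^2+2t_x\big)\,d\phi .
\end{align}
This is a one-component $\phi^4$ ferromagnet, so both Griffiths inequalities apply to it. Its magnetisation $m_x(t)$ decreases in $t$ and in $|\varphi^\perp|$. It is therefore at most the magnetisation $\bar m$ at $t=0$, $\varphi^\perp=0$. In that translation-invariant model, integration by parts gives
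\begin{align}\label{eq:mbar}
g\bar m^3\le g\avg{\phi_0^3}=\Big(\sum_xJ(x)-\nu'\Big)\bar m+h .
\end{align}
Thus $\bar m\le C(1+h^{1/3})$. Integrating in $h$ and averaging over $\varphi^\perp$ proves the upper bound.

For the lower bound we use the random walk representation \cite{BFS82}. For a walk $\omega$, let $J^\omega$ be the product of the couplings along it. Let $d\varrho_\omega(t)$ be the product measure whose factor at $x$ is $t_x^{j-1}dt_x/(j-1)!$ if $\omega$ visits $x$ exactly $j\ge1$ times, and a point mass at $0$ if $\omega$ avoids $x$. Put
\begin{align}
z_h(\omega_1,\dots,\omega_k)=\int\frac{\cZ_h(t_1+\dots+t_k)}{\cZ_h(0)}\prod_iJ^{\omega_i}d\varrho_{\omega_i}(t_i).
\end{align}
The representation states that
\begin{align}\label{eq:BFS}
m_x(t)\cZ_h(t)=h\sum_{\omega\text{ from }x}J^\omega\int\cZ_h(t+t')\,d\varrho_\omega(t').
\end{align}
The second Griffiths inequality gives $\partial_h\partial_{t_x}\log\cZ_h\le0$, and $\partial_{t_x}\partial_{t_y}\log\cZ_h\ge0$ for $x\ne y$. Together with \eqref{eq:BFS}, this yields:
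\begin{enumerate}
\item[(a)] $z_h(\omega_1,\dots,\omega_k)$ is non-increasing in $h$;
\item[(b)] $z_h(\omega,\omega')\ge z_h(\omega)z_h(\omega')$ if $\omega$ and $\omega'$ are disjoint;
\item[(c)] $h\sum_{\omega'\text{ from }x}z_h(\omega,\omega')\le\bar m\,z_h(\omega)$.
\end{enumerate}

Let $T(h)=\sum_\omega z_h(\omega)=h^{-1}\partial_h\log\cZ_h(0)$. By \eqref{eq:BFS} and (b),
\begin{align}
-T'(h)=h\sum_{\omega_1,\omega_2}\big(z_h(\omega_1)z_h(\omega_2)-z_h(\omega_1,\omega_2)\big)\le h\sum_{\omega_1\cap\omega_2\ne\emptyset}z_h(\omega_1)z_h(\omega_2).
\end{align}
If deleting a step $(y,x)$ splits a walk into $\omega$ and $\omega'$, then its weight is $J(x-y)z_h(\omega,\omega')$. Let $x$ be the first site of $\omega_1$ that lies on $\omega_2$, and delete the step entering $x$, if there is one. Sum the part of $\omega_1$ that starts at $x$ using (c). The earlier part avoids $\omega_2$, so (b) merges its weight with that of $\omega_2$. Finally, delete the step of $\omega_2$ that follows its first visit to $x$, if there is one, and use (a). With
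\[
\cS(x_1,\dots,x_k)=\sum_{\omega_i\text{ from }x_i}z_0(\omega_1,\dots,\omega_k),
\]
we obtain
\begin{align}\label{eq:tripod}
-T'(h)\le\bar m\sum_x\Big(\cS(x)+2\sum_yJ(x-y)\cS(x,y)+\sum_{y,y'}J(x-y)J(x-y')\cS(x,y,y')\Big).
\end{align}

Now average over the zero-field law of $\varphi^\perp$. The average of $z_0$ is the corresponding weight in the random walk representation of the $n$-component model. Hence $\avg{T(0)}=V\chi$ and
\begin{align}\label{eq:annealed}
k!\,\avg{\cS(x_1,\dots,x_k)}=\avg{\psi_{x_1}\cdots\psi_{x_k}\bar\psi(1)^k}\le\Big\langle\Big(\sum_i\psi_{x_i}+\bar\psi(1)\Big)^{2k}\Big\rangle\le C_k\chi^k .
\end{align}
The first inequality holds because all monomials in $\psi,\bar\psi$ have non-negative mean. The second is Lemma~\ref{lem:cum}(iii), since the square of the bracket has mean $2k\chi$. By Jensen's inequality,
\begin{align}
W(h\one)\ge\Big\langle\log\frac{\cZ_h(0)}{\cZ_0(0)}\Big\rangle=\int_0^hs\,\avg{T(s)}\,ds .
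\end{align}
The lower bound follows from \eqref{eq:tripod}, \eqref{eq:annealed} and $\chi\ge c$.

The case $g=\infty$ is the limit $g\to\infty$ with $\nu'=-ge^{-\nu}$. The bound on $\bar m$ from \eqref{eq:mbar} is uniform in this limit.
\end{proof}

\begin{corollary}\label{cor:zeros}
For $0<h\le1$ and $k\ge1$,
\begin{align}\label{eq:zeros}
\sum_j(\zeta_j^2+h^2)^{-2}\le CV\chi^3h^{-1},\qquad a_{k+1}\le C_k\chi^2V^{2/3}a_k,\qquad a_2\ge c .
\end{align}
\end{corollary}

\begin{proof}
The first bound follows from Proposition~\ref{prop:cubic} and $t-\log(1+t)\ge\frac12t^2(1+t)^{-2}$, applied with $t=h^2/\zeta_j^2$. Taking $h=\min\{\zeta_1,1\}$ gives $\zeta_1^{-1}\le C\chi V^{1/3}$, which implies the second. For the third, take a large constant $h$ in $\frac12\chi h^2-\frac1{24}a_2h^4\le V^{-1}W(h\one)\le C(h+h^{4/3})$.
\end{proof}

\section{Flow estimates--Part I, correlation length}\label{sec:I}

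Let $\rho_r=r^{-\alpha-\gamma/2}$. We fix $r_0$ large enough for Lemma~\ref{lem:dyson} and Corollary~\ref{cor:mu}, and so that $12\rho_r\le\tau_r\le1$ for $r\ge r_0$.

\begin{definition}
The pair $(\nu,L)$ is \emph{controlled} if $\chi_r\le2/\tau_r$ for all $r\in[r_0,R]$.
\end{definition}

Throughout this section $(\nu,L)$ is controlled, and all estimates are uniform over controlled pairs.

\subsection{Approximate resolvent identity}

We do not yet have a useful bound on the fourth cumulant at zero field. We therefore run the flow in a small real field, where \eqref{eq:zeros} applies.

\begin{lemma}\label{lem:dyson}
Let $r_0\le s\le r\le R$ and $\bar\chi=\max_{t\in[s,r]}\chi_t$. Then
\begin{align}\label{eq:dyson}
\max_p\big|\hat G_r-\hat G_s-\hat G_s\hat K_{s,r}\hat G_r\big|\le C(r/s)^{3\alpha}\,\bar\chi^{5/2}s^{-d'/2}\log r .
\end{align}
\end{lemma}

\begin{proof}
Let $b$ be the constant field $he_2$ with $0<h\le1$. Fix $p$, and let $X_t(h)$ be the Fourier transform at $p$ of the covariance of $\varphi^1$, with cut-off $t$ and field $b$. Rotation invariance gives $Z(b+z\one)=\prod_j(1+(h^2+z^2)/\zeta_j^2)$. So \eqref{eq:zeros} implies
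\begin{align}
u_2^b(\one)\le V\bar\chi,\qquad |u_4^b(\one)|=12\sum_j(\zeta_j^2+h^2)^{-2}\le CV\bar\chi^3/h .
\end{align}
Lemma~\ref{lem:cum}(i) and (ii) now give $0\le X_t\le\chi_t$ and $|\partial_h^2X_t|\le C\bar\chi^3/h$.

Let $h_0=c\bar\chi^{-2}\le1$. By the mean value theorem, $|\partial_hX_t|\le C\bar\chi^3$ at some point of $[h_0/2,h_0]$. Hence $|\partial_hX_t|\le C\bar\chi^3(1+|\log(h/h_0)|)$ on $(0,1]$. From now on let $h=(s^{d'}\bar\chi)^{-1/2}$. Since $\bar\chi\le Cr^\alpha$,
\begin{align}\label{eq:Xh}
|\partial_hX_t|\le C\bar\chi^3\log r,\qquad |X_t-\hat G_t(p)|\le C\bar\chi^{5/2}s^{-d'/2}\log r .
\end{align}

Differentiate \eqref{eq:flow} at $b$ in the two directions $e^{\pm ip\cdot x}e_1$. In the first term, expand $P_t$ in plane waves and use Lemma~\ref{lem:cum}(ii). In the second, note that $\varphi^1$ is uncorrelated with the other components. If $M\le\bar\chi h$ is the magnetisation, the result is
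\begin{align}
\partial_tX_t=w\big(\hat P_tX_t^2+M\partial_hX_t+O(\pi_t\bar\chi^3/h)\big)=w\big(\hat P_tX_t^2+O(\mathcal E)\big),
\end{align}
where $\mathcal E=\bar\chi^{7/2}s^{-d'/2}\log r$.

Put $U_t=X_t(1-\hat K_{s,t}X_s)-X_s$. Then $U_s=0$ and $0\le\hat K_{s,t}X_s\le2$, so
\[
\partial_tU_t=w\hat P_tX_tU_t+O(w\mathcal E).
\]
Since $X_t\le2/\tau_t$, Gr\"onwall's inequality gives $|U_r|\le C(r/s)^{2\alpha}\tau_s\mathcal E$. To conclude, use $\tau_s\bar\chi\le2(r/s)^\alpha$ and replace $X$ by $\hat G$ using \eqref{eq:Xh}.
\end{proof}

\begin{corollary}\label{cor:mu}
For $r_0\le s\le r\le R$, we have $|\mu_r-\mu_s|\le\rho_s$.
\end{corollary}

\begin{proof}
Suppose first that $\tau_r\ge\frac34\tau_s$, so that $(\tau_s-\tau_r)\chi_s\le\frac12$. The right side of \eqref{eq:dyson} is then $O(\bar\chi s^{-\gamma}\log s)$. For large $r_0$, taking $p=0$ shows that $\chi_s/2\le\chi_t\le3\chi_s$ for $t\in[s,r]$. Dividing \eqref{eq:dyson} by $\chi_s\chi_r$ gives $|\mu_r-\mu_s|\le Cs^{-\alpha-\gamma}\log s$. The general case follows by summing over a geometric sequence of scales.
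\end{proof}

\subsection{Exponential decay}

\begin{proposition}\label{prop:decay}
For every $\kappa>1$ and all sufficiently large $r\le R$,
\begin{align}\label{eq:decay}
G_r(x)\le C\chi_r\,e^{-|x|/r^\kappa}.
\end{align}
\end{proposition}

\begin{proof}
We first derive a criterion for decay. Heat kernel bounds give
\begin{align}
D_r:=\sum_x|x|e^{|x|/r}J_r(x)\le C\Big(1+\int_1^rt^{-\alpha}dt\Big).
\end{align}
Let $\ell=\lfloor r^\kappa\rfloor$. Average Lemma~\ref{lem:simon} over $S=B_k$ with $2\ell\le k<3\ell$. This gives
\[
G_r(y)\le\sum_z\Theta(z)G_r(y-z)\quad(|y|\ge3\ell),\qquad \Theta(z)=\frac2\ell\sum_{z'}N_{zz'}J_r(z-z')G_r(z'),
\]
where $N_{zz'}\le|z-z'|$ is the number of these balls that separate $z$ from $z'$. If $N_{zz'}>0$, then $|z|\le3\ell+|z-z'|$, and either $|z'|\ge\ell$ or $|z-z'|\ge\ell$. Hence
\begin{align}
\sum_z\Theta(z)e^{|z|/\ell}\le\frac{CD_r}\ell\Big(\sum_{|x|\ge\ell}G_r(x)+\chi_re^{-\ell/2r}\Big).
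\end{align}
If this is less than $1$, the maximum of $G_r(y)e^{|y|/\ell}$ is attained in $B_{3\ell}$, and \eqref{eq:decay} follows. It therefore suffices to prove
\begin{align}\label{eq:criterion}
D_r\sum_{|x|\ge\ell}G_r(x)=o(\ell).
\end{align}
We may assume $\ell\le L/6$, since \eqref{eq:decay} is trivial otherwise.

As $\chi_r\le Cr^\alpha$, \eqref{eq:criterion} holds for all $\kappa>\max\{1,\alpha\}$. So let $\alpha>1$, in which case $D_r\le C$. Let $\kappa_*$ be the infimum of those $\kappa>1$ for which the proposition holds, and suppose $\kappa_*>1$. Put $s=r^{1-\vartheta}$, with $\vartheta>0$ small and $(1-\vartheta)\kappa_*>1$.

The kernel $Q=G_s*K_{s,r}$ is symmetric and non-negative. By Corollary~\ref{cor:mu}, $\mu_s\ge-\frac12\tau_r-\rho_s\ge-\frac34\tau_r$. Therefore
\begin{align}
1-\hat Q(0)=\frac{\tau_r+\mu_s}{\tau_s+\mu_s}\ge\frac14r^{-\alpha\vartheta}.
\end{align}
Solving \eqref{eq:dyson} for $\hat G_r$ gives
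\begin{align}\label{eq:neumann}
G_r=\sum_{k\ge0}Q^{*k}*G_s+E,\qquad\max_p|\hat E(p)|\le r^{\alpha-\gamma+C\vartheta}=o(r),
\end{align}
where the last step uses $\gamma>\alpha-1$.

Let $\varepsilon>0$. In the series, the terms with $k>r^{\alpha\vartheta+\varepsilon}$ have total mass $O(r^{-\infty})$. The same is true of the parts of $Q$ and $G_s$ outside the ball of radius $s^{\kappa_*}r^\varepsilon$. Apply Hoeffding's inequality to what remains. For every
\begin{align}\label{eq:newkappa}
\kappa>(1-\vartheta)\kappa_*+\vartheta\alpha/2,
\end{align}
it shows that the series has mass $O(r^{-\infty})$ outside $B_{\ell/4}$.

Let $\Xi=|B_{\ell/4}|^{-1}1_{B_{\ell/2}}*1_{B_{\ell/4}}$. It takes values in $[0,1]$, equals $1$ on $B_{\ell/4}$, and vanishes for $|x|\ge\ell$. By the Cauchy--Schwarz inequality, $V^{-1}\sum_p|\hat\Xi(p)|\le C$. Testing \eqref{eq:neumann} against $1-\Xi$ gives $\sum_{|x|\ge\ell}G_r(x)=o(r)$. Thus \eqref{eq:criterion} holds for all $\kappa$ in \eqref{eq:newkappa}. Since $\alpha/2<1<\kappa_*$, this contradicts the definition of $\kappa_*$.
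\end{proof}

\section{Flow estimates--Part II, the critical point}\label{sec:II}

\subsection{Comparison of tori}

A set of $k$ points can be split into two parts whose distance is at least $1/k$ times its diameter. By Lemma~\ref{lem:decouple} and Proposition~\ref{prop:decay}, a controlled pair therefore satisfies
\begin{align}\label{eq:cumdecay}
\big|u_k(\delta_{x_1}e_{i_1},\dots,\delta_{x_k}e_{i_k})\big|\le C_kr^{C_k}\exp\Big(-\frac{\operatorname{diam}\{x_1,\dots,x_k\}}{2kr^\kappa}\Big)
\end{align}
for each $\kappa>1$ and all large $r\le R$. We cannot compare two tori by monotonicity in the couplings. Instead, we pin the distant spins with a strong field.

\begin{proposition}\label{prop:local}
Let $(\nu,L)$ and $(\nu,L')$ be controlled, let $r$ be large, and let $L,L'\ge r^{1+\delta}$. Then $a_k^L=a_k^{L'}+O(r^{-\infty})$ for each $k$, and $G^L_r(x)=G_r^{L'}(x)+O(r^{-\infty})$ for $|x|\le r$.
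\end{proposition}

\begin{proof}
Put $\ell=r^{1+\delta/2}$, $A=B_\ell$ and $A'=\Lambda\setminus B_{2\ell}$. By \eqref{eq:cumdecay}, it suffices to show that the moments of each fixed order of $\varphi|_A$ agree on the two tori up to $O(r^{-\infty})$. Let $b=h1_{A'}e_2$ with $0\le h\le r^N$, where $N$ is a large constant.

\medskip\noindent\emph{The field has little effect in $A$.}
Let $\epsilon=u_2(1_Ae_1,1_{A'}e_1)$, which is $O(r^{-\infty})$. The Ward identity for a global rotation and Lemma~\ref{lem:cum}(iii) give
\begin{align}
h\,u_2^b(1_Ae_1,1_{A'}e_1)=DW(b)[1_Ae_2]\le h\epsilon .
\end{align}
The direction $1_{A'}e_2$ is a linear combination of the fields $1_{A'}(e_1\pm ie_2)\in\cC$. So, for $f\in\cC$ supported in $A$ with $\|f\|_\infty\le1$, Lemma~\ref{lem:cum}(i) gives
\begin{align}
|\partial_hu_k^b(f)|\le4\,k!\,\epsilon\,u_2^b(f)^{(k-1)/2}.
\end{align}
The case $k=2$ shows that $u_2^b(f)\le r^C$ for $h\le r^N$. Then $u_k^b(f)=u_k(f)+O(r^{-\infty})$ for all $k$. By polarisation, the field changes the moments of $\varphi|_A$ by $O(r^{-\infty})$.

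\medskip\noindent\emph{The field pins the spins in $A'$.}
Let $h=r^N$, and first suppose $g<\infty$. With $t=(h/g)^{1/3}$ and $y\in A'$, integration by parts in the field $b$ gives
\begin{align}
g\big\langle(|\varphi_y|^2\varphi_y-t^3e_2)\cdot(\varphi_y-te_2)\big\rangle=n+\big\langle\big((J_r*\varphi)_y-\nu'\varphi_y\big)\cdot(\varphi_y-te_2)\big\rangle .
\end{align}
The left side is at least $\frac12gt^2\|\varphi_y-te_2\|_{L^2}^2$. By Lemma~\ref{lem:moments}, the right side is at most $n+Ct\|\varphi_y-te_2\|_{L^2}$. Hence $\|\varphi_y-te_2\|_{L^2}\le C/t$.

Given $\varphi|_{A'}$, the spins in $B_{2\ell}$ feel the field $J_r*(1_{A'}\varphi)$. At each site, this is within $C/t$ in $L^2$ of the deterministic field $t(J_r*1_{A'})e_2$. The deterministic field and the interaction inside $B_{2\ell}$ agree on the two tori up to $O(r^{-\infty})$. In fields of size $O(t)$, the spins have size $O(t^{1/3})$ by Lemma~\ref{lem:moments}. Interpolating linearly between the Hamiltonians, we see that the two laws of $\varphi|_{B_{2\ell}}$ are within $r^Ct^{-2/3}$ in total variation.

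For $g=\infty$, take $t=e^{-\nu/2}$. The conditional law of $\varphi_y$ gives $\|\varphi_y-te_2\|_{L^2}\le Ch^{-1/2}$, and the same argument bounds the distance by $r^Ch^{-1/2}$.

\medskip
By the first step, the moments of $\varphi|_A$ in the field $b$ are bounded by powers of $r$ that do not depend on $N$. Since $N$ is arbitrary, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{The final integral}\label{sec:final}

We have $\hat K_{R,\infty}(0)=\tau_R$, while $\hat K_{R,\infty}(p)=O(L^{-\infty})$ for $p\neq0$. Let $\avg\cdot^\sim$ be the measure $\avg\cdot_R$ tilted by $\exp(\frac12\tau_RV|\Phi|^2)$. By linear interpolation and Lemma~\ref{lem:moments}, it differs from the model of Definition~\ref{def:model} by $O(L^{-\infty})$, both in total variation and in its two-point function.

Given $\varphi$, let $y\in\R^n$ be Gaussian with mean $\tau_R\Phi$ and covariance $\tau_R/V$. Then $y$ has density proportional to
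\begin{align}\label{eq:ylaw}
\exp\Big(-\frac{V|y|^2}{2\tau_R}+W_R(y)\Big),\qquad W_R(y)=\sum_j\log\Big(1+\frac{|y|^2}{\zeta_j^2}\Big).
\end{align}
Given $y$, the law of $\varphi$ is $\avg\cdot_R$ in the constant field $y$. The susceptibility $\tilde\chi$ of $\avg\cdot^\sim$ satisfies
\begin{align}\label{eq:chitilde}
\tilde\chi\ge\chi_R,\qquad\text{and}\qquad\tilde\chi\le1/\mu_R\quad\text{if }\mu_R>0 .
\end{align}
The first bound holds because the tilt increases in $|\Phi|$. For the second, $V\E(y^1)^2=\tau_R+\tau_R^2\tilde\chi$. This is at most $(\tau_R^{-1}-\chi_R)^{-1}$, since $W_R(y)-\frac12V\chi_R|y|^2$ decreases in $|y|$.

\subsection{Continuity argument}

\begin{proposition}\label{prop:critical}
We have $\nu_*=\nu_c$. There is $L_0$ such that, for $L\ge L_0$, the pair $(\nu_c,L)$ is controlled and
\begin{align}\label{eq:critical}
\tau_r\chi_r=1+O(r^{-c}),\qquad r_0\le r\le R .
\end{align}
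\end{proposition}

\begin{proof}
For fixed $L$, the quantity $\max_{r\in[r_0,R]}\tau_r\chi_r$ is continuous in $\nu$. We use the following principle three times. Suppose that, on an interval of $\nu$, being controlled implies $\mu_r\ge-\tau_r/4$ for all $r\in[r_0,R]$. Then the maximum never lies in $(4/3,2]$. So if one point of the interval is controlled, all are.

Write $s=L^{1-\delta}$. Choose $L_0$ so that, for $L\ge L_0$, we have $s\ge r_0$ and $12\rho_s\le\tau_R$. This is possible by \eqref{eq:delta}. By Proposition~\ref{prop:local}, we may also assume that
\begin{align}\label{eq:mulocal}
|\mu_s^L-\mu_s^{L'}|\le\rho_s\qquad\text{if }L'\ge L\text{ and }(\nu,L),(\nu,L')\text{ are controlled.}
\end{align}

\medskip\noindent\emph{Step 1.} Fix $\nu_1\in(\nu_*,\nu_+)$. By \eqref{eq:chitilde} and the definition of $\nu_*$, every large enough $L'$ has $\mu^{L'}\ge0$ at its final scale, for all $\nu\in[\nu_1,\nu_+]$. If $(\nu,L')$ is controlled, Corollary~\ref{cor:mu} gives $\mu_r^{L'}\ge-\rho_r$. Since $(\nu_+,L')$ is controlled, so is $(\nu,L')$ for all $\nu\in[\nu_1,\nu_+]$.

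\medskip\noindent\emph{Step 2.} Let $L\ge L_0$ and take $L'\ge L$ as in Step~1. If $\nu\in[\nu_1,\nu_+]$ and $(\nu,L)$ is controlled, then \eqref{eq:mulocal} and Corollary~\ref{cor:mu} give
\begin{align}\label{eq:mulower}
\mu_r^L\ge-3\rho_{\min\{r,s\}}\ge-\tau_r/4 .
\end{align}
So $(\nu,L)$ is controlled on the whole interval. Letting $\nu_1\downarrow\nu_*$, we find that $(\nu_*,L)$ is controlled and satisfies \eqref{eq:mulower}.

\medskip\noindent\emph{Step 3.} Suppose that $\mu_s^L>3\rho_s$ at $\nu_*$ for some $L\ge L_0$. On an open interval around $\nu_*$, this inequality persists and $(\nu,L)$ stays controlled. If $L'\ge L$ and $(\nu,L')$ is controlled, then $\mu_r^{L'}\ge\rho_s$ for $r\ge s$, and $\mu_r^{L'}\ge-\rho_r$ for $r\le s$. Hence every $L'\ge L$ is controlled on that interval. By \eqref{eq:chitilde}, $\chi^{L'}$ is then bounded there uniformly in $L'$, contrary to the definition of $\nu_*$.

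\medskip
Thus $|\mu_r^L|\le4\rho_{\min\{r,s\}}$ at $\nu_*$, which gives \eqref{eq:critical} by \eqref{eq:delta}. Finally, \eqref{eq:chitilde} shows that $\chi^L(\nu_*)\to\infty$, so $\nu_*=\nu_c$.
\end{proof}

\section{Flow estimates--Part III, convergence}\label{sec:III}

From now on $\nu=\nu_c$, $L\ge L_0$ and $r_1\le r\le R$, where $r_1$ is a large constant. A dot denotes $\partial_r$. By \eqref{eq:critical}, $\chi=\chi_r\asymp r^\alpha$ and $w\chi\asymp1/r$.

\subsection{Coupling constants}

\begin{proposition}\label{prop:couplings}
There is $g_*\in(0,\infty)$ such that
\begin{align}\label{eq:couplings}
\frac{a_2}{\chi^4}=6g_*+O(r^{-c}),\qquad a_k\le C_k\chi^{3k-2},\qquad|\mu_r|\le C\min\{r,L^{1-\delta}\}^{\alpha-d'} .
\end{align}
\end{proposition}

\begin{proof}
Differentiate \eqref{eq:flow} $2k$ times in the direction $\one$ at zero field. Expanding $P_r$ in plane waves and using Lemma~\ref{lem:cum}(ii), we get
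\begin{align}\label{eq:hierarchy}
\dot a_k=w\Big(\frac12\sum_{i+j=k+1}\binom{2k}{2i-1}a_ia_j+O(\pi_ra_{k+1})\Big).
\end{align}
Apply the second bound of \eqref{eq:zeros} on the torus of side $\min\{L,\lceil r^{1+\delta}\rceil\}$, and transfer it by Proposition~\ref{prop:local}. By \eqref{eq:delta} and \eqref{eq:pi},
\begin{align}
\pi_ra_{k+1}\le C_kr^{\alpha+\frac23d(1+\delta)-d'}\chi a_k+O(r^{-\infty})\le C_kr^{-c}\chi a_k+O(r^{-\infty}).
\end{align}
In particular $\dot\chi=w\chi^2(1+O(r^{-c}))$. For $k\ge2$, the ratios $\lambda_k=a_k/\chi^{2k}$ therefore satisfy
\begin{align}\label{eq:lambda}
|\dot\lambda_k|\le\frac{C_k}r\Big(r^{-c}\lambda_k+\chi\sum_{i+j=k+1,\;i,j\ge2}\lambda_i\lambda_j\Big)+O(r^{-\infty}).
\end{align}
Their values at $r_1$ are bounded uniformly in $L$, by \eqref{eq:cumdecay}. Induction on $k$ gives $\lambda_k\le C_k\chi^{k-2}$, which is the second claim.

For $k=2$ the sum in \eqref{eq:lambda} is empty, and the bound $a_2\ge c$ lets us absorb the last term into the first. So $|\partial_r\log\lambda_2|\le Cr^{-1-c}$. Thus $\lambda_2\asymp1$, and $\lambda_2$ varies by $O(s^{-c})$ on $[s,R]$. Given two pairs $(r,L)$ and $(r',L')$ with $r\le r'$, compare them at $s=r^{1/(1+\delta)^2}$ using Proposition~\ref{prop:local}. Their values of $\lambda_2$ differ by $O(r^{-c})$, which proves the first claim.

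Finally, \eqref{eq:hierarchy} with $k=1$ now gives $|\dot\mu_r|\le Cr^{\alpha-d'-1}$. For $s\le L^{1-\delta}$, compare $\mu_s^L$ with $\mu_s^{L'}$ and let $L'\to\infty$. At the final scale of $L'$, we have $\mu^{L'}\to0$ by \eqref{eq:critical}. Hence $|\mu_s^L|\le Cs^{\alpha-d'}$. Integrating the bound on $\dot\mu_r$ once more covers $r>L^{1-\delta}$.
\end{proof}

\subsection{Two-point function}

Let $\cG_r=((-\Delta)^{\alpha/2}+K_{r,\infty})^{-1}$ on $\Lambda$. It satisfies
\begin{align}
\hat\cG_r^{-1}=\tau_r+\int_0^r(1-\hat P_t)w(t)\,dt,\qquad\dot\cG_r=w\,\cG_r*P_r*\cG_r .
\end{align}

\begin{lemma}\label{lem:fourier}
If $\ell=\min\{r,1/|p|\}$ is large, then $\hat G_r(p)=\hat\cG_r(p)(1+O(\ell^{-c}))$.
\end{lemma}

\begin{proof}
Let $s=\ell^{1-\vartheta}$ with $\vartheta>0$ small. By Proposition~\ref{prop:decay}, $\hat G_s(p)=\chi_s(1+O(|p|^2s^{2+\varepsilon}))$ for every $\varepsilon>0$. Since $\alpha<2$, this and \eqref{eq:critical} give
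\begin{align}
\hat G_s^{-1}-\hat\cG_s^{-1}=\mu_s+O(|p|^2s^{2-\alpha+\varepsilon})=O(\ell^{-\alpha-c}).
\end{align}
By \eqref{eq:flow}, Lemma~\ref{lem:cum}(ii) and \eqref{eq:couplings},
\[
\partial_t\hat G_t=w\hat P_t\hat G_t^2+O(t^{-1-2\gamma}).
\]
So $\hat G_t\ge cs^\alpha$ for $t\ge s$, and $\hat G_t^{-1}-\hat\cG_t^{-1}$ changes by $O(s^{-2\alpha})$ on $[s,r]$. The claim follows because $\hat\cG_r^{-1}\ge c\ell^{-\alpha}$.
\end{proof}

For pointwise estimates we keep two marked sites. Call $z\mapsto e^{ip\cdot z}e$ a \emph{plane wave} if $e\in\C^n$ and $|e|\le1$. For $x\in\Lambda$ and $k\ge1$, let
\begin{align}
q_k(r)=\chi^{1-3k}\sup\big|u_{2k+2}(\delta_0e_1,\delta_xe_1,v_1,\dots,v_{2k})\big|,
\end{align}
where the supremum is over plane waves.

\begin{lemma}\label{lem:obs}
We have $q_k(r)\le C_k$, uniformly in $x$. If $\varepsilon\in(0,1)$ is fixed and $s=|x|^{1-\varepsilon}$ is large, then $q_k(r)\le C_ks^{-\alpha}$ for $r\ge s$.
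\end{lemma}

\begin{proof}
By translation invariance and Lemma~\ref{lem:cum}(ii), the field
\[
z\mapsto\big(u_{2j}(\delta_ze_i,v_1,\dots,v_{2j-1})\big)_{i\le n}
\]
is a plane wave times a number of size at most $C^ja_j$. For $j=1$ the size is at most $\chi$. Expanding $\delta_x$ in plane waves gives the crude bound $q_k\le C_k\chi^{1-3k}a_{k+1}\le C_kr^{2\alpha}$.

Differentiate \eqref{eq:flow} at zero field in the directions $\delta_0e_1,\delta_xe_1,v_1,\dots,v_{2k}$. After division by $w\chi^{3k}$, the resulting terms are bounded as follows, using \eqref{eq:couplings}.
\begin{itemize}
\item The first term of \eqref{eq:flow} contributes at most $C_k\pi_r\chi^2q_{k+1}$.
\item Products in which the marked sites are in different factors contribute at most $C_k\pi_r\chi^2$. To see this, expand $P_r$ in plane waves.
\item If both marked sites are in one factor, the other factor acts on it as a plane wave. If the other factor carries a single $v_i$, the contribution is at most $q_k$, and there are $2k$ such terms. The remaining terms contribute at most $C_k\sum_{j<k}q_j$.
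\end{itemize}
Since $\pi_r\chi^2\le Cr^{-\alpha-2\gamma}$, we obtain, for almost every $r$,
\begin{align}
\dot q_k\le w\chi\Big(-(k-1)q_k+C_kr^{-c}q_k+C_k\sum_{j<k}q_j+C_kr^{-\alpha-2\gamma}(1+q_{k+1})\Big).
\end{align}

Suppose that $q_k\le C_kr^\kappa$ for all $k$, with some $\kappa\ge0$. By Gr\"onwall's inequality and induction on $k$, using the damping term when $k\ge2$,
\begin{align}\label{eq:qiter}
q_k(r)\le C_k\Big(\max_{j\le k}q_j(s)+\int_s^rt^{\kappa-\alpha-2\gamma-1}dt\Big),\qquad r_1\le s\le r .
\end{align}
With $s=r_1$, this improves $\kappa=2\alpha$ to $\kappa=\alpha$, and then to $\kappa=0$. For $s=|x|^{1-\varepsilon}$, we have $q_j(s)=O(s^{-\infty})$ by \eqref{eq:cumdecay}. The second claim is then \eqref{eq:qiter} with $\kappa=0$.
\end{proof}

\begin{proposition}\label{prop:GR}
Uniformly in $x$, we have $G_R(x)=G_r(x)+O(r^{\alpha-d}+V^{-2/3})$. For large $|x|$,
\begin{align}\label{eq:GR}
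G_R(x)=\cG(x)+O(|x|^{\alpha-d-c}+V^{-2/3}).
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:flow},
\begin{align}
\dot G_r(x)=w\big((G_r*P_r*G_r)(x)+O(\pi_r\chi^2q_1)\big).
\end{align}
The right side is $O(r^{\alpha-1}\pi_r)$. The first claim follows from the first bound in \eqref{eq:pi}, since $R^\alpha/V\le V^{-2/3}$.

Apply Lemma~\ref{lem:fourier} for $|p|\le r^{-1/2}$, and note that $\hat P_r(p)=O(r^{-\infty})$ otherwise. This shows that $G_r*P_r*G_r$ and $\cG_r*P_r*\cG_r$ differ pointwise by $O(\pi_r\chi^2r^{-c})$. Integrating from $s=|x|^{1-\varepsilon}$ and using Lemma~\ref{lem:obs}, we get
\begin{align}
G_R(x)-\cG_R(x)=G_s(x)-\cG_s(x)+O(s^{\alpha-d-c}+V^{-2/3}),
\end{align}
with $c$ independent of $\varepsilon$. We take $\varepsilon$ small.

We have $G_s(x)=O(s^{-\infty})$ by Proposition~\ref{prop:decay}. The same holds for $\cG_s(x)$, which is the Green function of a walk with jump rates $J_s$ killed at rate $\tau_s$. Indeed, $\sum_zJ_s(z)(\cosh(cz_1/s)-1)\le\tau_s/2$ for small $c$.

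Finally, for $p\ne0$, $\hat\cG_R(p)$ equals the symbol of $(-\Delta)^{-\alpha/2}$ up to $O(L^{-\infty})$. Hence
\begin{align}
\cG_R(x)=\frac1{V\tau_R}+\frac1{\Gamma(\alpha/2)}\int_0^\infty\Big(e^{t\Delta}(x)-\frac1V\Big)t^{\alpha/2-1}dt+O(L^{-\infty}).
\end{align}
Splitting the integral at $t=L^2$ shows that this is $\cG(x)+O(V^{-2/3})$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

For parts (i)--(iii), we may work with the measure $\avg\cdot^\sim$ and the variable $y$ of Section~\ref{sec:final}. All quantities are taken at $r=R$, so $\chi\le CV^{1/3}$.

\subsection{Scaling limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Put $m=\chi y$. By \eqref{eq:ak} and \eqref{eq:couplings}, the exponent in \eqref{eq:ylaw} equals
\begin{align}
-V\Big(\frac{\mu_R}{2\tau_R\chi}|m|^2+\frac{g_*+o(1)}4|m|^4+O(\chi|m|^6)\Big).
\end{align}
By \eqref{eq:couplings} and \eqref{eq:delta}, $\mu_R=o(V^{-1/2})$. In the variable $Y_L=(g_*V)^{1/4}m$, the exponent therefore tends locally uniformly to $-\frac14|Y_L|^4$. The function $\frac12V\chi|y|^2-W_R(y)$ is convex in $|y|^2$ and vanishes at $0$, so the exponent is at most $-c|Y_L|^2$ for $|Y_L|\ge1$. Thus $Y_L\to Y$ in distribution, with uniformly Gaussian tails. Since $y-\tau_R\Phi$ has covariance $\tau_R/V$, we also have $V^{1/4}(\Phi-m)\to0$ in probability.

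For every $k$, we have $\zeta_1^{-2k}\le Va_k\le C_kV\chi^{3k}$. So $\zeta_1^{-1}\le\chi^{3/2}V^{o(1)}$, and
\begin{align}\label{eq:good}
|y|/\zeta_1\le L^{-c},\qquad\chi|m|^2\le L^{-c}\qquad\text{when }|m|\le V^{-1/5}.
\end{align}
By Lemma~\ref{lem:cum}(ii), the term of degree $2k$ in the Taylor series of $W_R$ has norm at most $C^k\sum_j\zeta_j^{-2k}$ with respect to $\|\cdot\|_\infty$. The series converges for $\|h\|_\infty\le c\zeta_1$.

Let $Y_L$ lie in a bounded set. Then $|y|$ and $\|f_L\|_\infty$ are both $O(V^{-1/4}/\chi)$, because $\alpha(1+2\delta)<d/2$. In the expansion of $W_R(y+if_L)$, the terms linear in $f_L$ vanish by translation invariance. Hence
\begin{align}
W_R(y+if_L)-W_R(y)=-\tfrac12(f_L,G_R*f_L)+O\big(Va_2\|f_L\|_\infty^2V^{-1/2}\chi^{-2}\big).
\end{align}
The error is $O(L^{\alpha(1+2\delta)-d/2})=o(1)$. By Lemma~\ref{lem:fourier} and the rapid decay of the Fourier coefficients of $f$,
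\[
(f_L,G_R*f_L)\to(f,(-\Delta)^{-\alpha/2}f).
\]
So the conditional characteristic function of $(f_L,\varphi)$ given $y$ converges to that of $N_f$, uniformly for bounded $Y_L$. This proves (iii).
\end{proof}

\subsection{Two-point function and plateau}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
The event $|m|>V^{-1/5}$ has probability $O(L^{-\infty})$. By Lemma~\ref{lem:moments}, it contributes $O(L^{-\infty})$ to $G^L(x)$. On its complement, the conditional mean of each spin is $m(1+O(\chi|m|^2))$.

Expand the conditional covariance of $\varphi_0^1$ and $\varphi^1_x$ in powers of $y$. The constant term is $G_R(x)$. The term of degree $2k$ is bounded both by
\[
q_k(R)\,|m|^2(\chi|m|^2)^{k-1}\qquad\text{and by}\qquad\chi\,(C|y|/\zeta_1)^{2k}.
\]
Use the first bound for $k$ up to a large constant and the second beyond it. By \eqref{eq:good} and Lemma~\ref{lem:obs},
\begin{align}\label{eq:plateau}
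G^L(x)=G_R(x)+\frac{\E|Y|^2}{n\sqrt{g_*V}}\Big(1+O\big((1+|x|)^{-c}\big)+o(1)\Big),
\end{align}
where $o(1)\to0$ as $L\to\infty$, uniformly in $x$.

For fixed $x$, \eqref{eq:plateau} and Proposition~\ref{prop:GR} give $G^L(x)=G_r^L(x)+O(r^{\alpha-d}+V^{-1/2})$. By Proposition~\ref{prop:local}, $(G^L(x))_L$ is a Cauchy sequence. Now insert \eqref{eq:GR} into \eqref{eq:plateau}. Letting $L\to\infty$ gives $G^{\Z^d}(x)=\cG(x)+O(|x|^{\alpha-d-c})$, which is (i). For finite $L$, the same formula is (ii).
\end{proof}

\subsection{Critical isotherm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
Let $p_r(h)=V^{-1}W_r(h\one)$ for $h\in\R$. Rotate the field to the direction $e_2$ and apply Lemma~\ref{lem:cum}(ii) with $k=1$. Then \eqref{eq:flow} gives
\begin{align}
\partial_rp_r=\tfrac12w\,(p_r')^2+O(w\pi_r\chi_r).
\end{align}
Along any path $h(r)$, the derivative of $p_r(h(r))$ is therefore at least $-\dot h^2/2w$, up to this error. Equality holds when $\dot h=-wp_r'$, and this equation is globally solvable since $|p_r'(h)|\le\chi_r|h|$. With $T=\tau_s-\tau_R$, we obtain
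\begin{align}\label{eq:hopf}
p_R(h)=\sup_{y\in\R}\Big(p_s(y)-\frac{(y-h)^2}{2T}\Big)+O(s^{-d'}).
\end{align}
Also $|p_\infty(h)-p_R(h)|\le C\tau_R$ for $|h|\le1$, by Lemma~\ref{lem:moments}.

For small $h>0$, choose $s$ with $\tau_s=h^{1/2}$, and take $L$ large. Then $s^{-d'}=O(h^{3/2})$, and $\mu_s=O(h)$ by \eqref{eq:couplings}. With $y=Tm$, the function in \eqref{eq:hopf} is
\begin{align}
hm-\frac{h^2}{2T}-\frac12T\chi_s(\mu_s+\tau_R)m^2-\Big(\frac12\chi_sy^2-p_s(y)\Big).
\end{align}
The last bracket is convex in $m^2$. For $m=O(h^{1/3})$, we have $\chi_sm^2\to0$, so the bracket equals $\frac14(g_*+o(1))m^4$ by \eqref{eq:couplings}. Letting $L\to\infty$ and then $h\downarrow0$, we find
\begin{align}
p_\infty(h)\sim\sup_m\Big(hm-\frac{g_*}4m^4\Big)=\frac34g_*^{-1/3}h^{4/3}.
\end{align}
Since $p_\infty$ is convex and $p_\infty'=M^L$, this relation may be differentiated, which gives (iv).
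\end{proof}

\end{document}
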